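# Entire curves without rational curves: a counterexample to Cherry's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cherry's conjecture predicts that a smooth projective variety over a non-Archimedean field admits a nonconstant analytic map from the affine line only if it contains a rational curve. We disprove this over every complete, algebraically closed, nontrivially valued field, including $\mathbb C_p$. The counterexamples are smooth hypersurfaces. We also show that the existence of an entire curve is not invariant under automorphisms of the ground field, so no purely algebraic criterion can replace the conjectured one.

## 1. Introduction

Let $K$ be an algebraically closed field, complete for a nontrivial non-Archimedean absolute value. An *entire curve* in a $K$-variety $X$ is a nonconstant analytic map $\mathbb A^{1,\mathrm{an}}\to X^{\mathrm{an}}$. A *rational curve* is a nonconstant morphism $\mathbb P^1\to X$.

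Cherry [Ch96] defined an analogue $d_X$ of the Kobayashi semi-distance on $X(K)$. It is the infimum of $\sum|z_j-w_j|$ over chains of analytic maps from the closed unit disc, with marked points $z_j,w_j$, that join the two given points.

**Conjecture** (Cherry [Ch94, Ch96]; see [RV, Conjecture 1]). *For a smooth projective variety $X$ over $K$, the following are equivalent:*

1. *$d_X$ is a distance;*
2. *$X$ has no entire curve;*
3. *$X$ has no rational curve.*

The implications (1)⇒(2)⇒(3) are immediate. For the first, if $f$ is entire, the discs $z\mapsto f(Rz)$ with $|R|\to\infty$ show that $d_X$ vanishes on $f(K)$.

**Previous results.** Cherry proved the conjecture for curves, abelian varieties and large classes of surfaces [Ch93, Ch94, Ch96]. An, Cherry and Wang [ACW] extended the absence of entire curves to semi-abelian varieties. Rodríguez Vázquez [RV] added a fourth condition, on normal families, and proved the enlarged conjecture for curves in residue characteristic zero. Javanpeykar and Vezzani [JV] showed that a related form of hyperbolicity passes from the special fibre of a model to its generic fibre. To my knowledge, no counterexample was known, even among singular projective varieties.

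**New results.**

**Theorem A.** *Let $n\ge 6$; if $\operatorname{char}K=2$, let $n$ be sufficiently large. There is a smooth hypersurface $X\subset\mathbb P^{n+1}_K$, with ample canonical bundle, that has an entire curve but no rational curve. The Zariski closure of this entire curve is a threefold $Z$. If $\operatorname{char}K=0$, every entire curve of $X$ lies in $Z$.*

Thus (3) implies neither (2) nor (1), over any $K$. The valuation must be nontrivial here, since otherwise all entire functions are polynomials.

The passage from $Z$ to $X$ is a general construction. For a reduced closed subscheme $\emptyset\neq Z\subset\mathbb P^N$ with $N\geq2$, let $Z_k$ be the locus where the Zariski tangent space has dimension $k$. Consider the condition

$$\dim Z_k<N-k\quad\text{whenever } Z_k\neq\emptyset. \tag{S}$$

Every $Z$ satisfies (S) after a linear embedding into a larger projective space.

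**Theorem B.** *Let $\operatorname{char}K=0$, and let $Z\subset\mathbb P^N$ satisfy (S). Choose $e$ such that $\mathcal I_Z(e-1)$ is globally generated. For every $d>e+N^3(e+N^2)$ there is a smooth hypersurface $X\supset Z$ of degree $d$ all of whose entire curves lie in $Z$.*

**Theorem C.** *Suppose that $K$ contains a trivially valued, algebraically closed subfield of infinite transcendence degree over the prime field. (For example, take the completed algebraic closure of $\mathbb C((t))$.) For $X$ as in Theorem A, there is a field automorphism $\sigma$ of $K$ such that $X^\sigma$ has no entire curve.*

The varieties $X$ and $X^\sigma$ are isomorphic as schemes, yet only one of them has an entire curve.

I do not address the implication (2)⇒(1). The examples are consistent with the non-Archimedean Green–Griffiths–Lang conjecture of [JV], because $Z$ is dominated by an abelian variety.

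**Method.** One step in the passage from $Z$ to $X$ uses the idea of Levin and Wang [LW]. Runge's principle says that, at a given radius, an entire curve cannot be close to every member of a family of divisors with empty intersection. When the divisors $D_i$ do meet, Levin and Wang blow up their intersection and check that the divisors $\pi^*D_i-E$ remain positive enough to apply the principle upstairs.

In [LW] the intersection is a finite set, and the goal is to exclude entire curves. Here the intersection is a prescribed variety $Z$, and the goal is to exclude only the curves outside $Z$. We combine their idea with Fermat-type equations and Wronskians, as in [MN, SY], and with a decomposition of vanishing sums as in [BM].

The variety $Z$ is a Kummer threefold $A/\pm1$, which has no rational curves by a theorem of Pirola. Its entire curve has an analogue in the arithmetic dictionary used in [LW], where $\mathbb A^1$ corresponds to $\mathbb Z$. The double cover $\mathbb G_m\to\mathbb A^1$, $w\mapsto w+w^{-1}$, plays the role of a real quadratic ring, and $w$ is a unit of norm one. An analytic homomorphism $\mathbb G_m\to A$ descends along this cover to a map $\mathbb A^1\to A/\pm1$.

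## 2. Entire functions

We use the following standard facts [Ch09]. An entire function without zeros is constant, and so is a bounded one. Finitely many entire functions, not all zero, have a greatest common divisor. An analytic map $\mathbb A^1\to\mathbb P^N$ is given by entire functions without common zero. The same holds on $\mathbb G_m$, with everywhere convergent Laurent series.

For entire $g=\sum c_nz^n$, put $|g|_r=\max|c_n|r^n$. This norm is multiplicative, ultrametric and nondecreasing in $r$. We always take $r\ge1$, so that $|g'|_r\le|g|_r$. The symbol $O(1)$ denotes a bounded function of $r\geq 1$.

For a nonzero tuple $g=(g_i)$ of entire functions, put
$$\|g\|_r=\max_i|g_i|_r,\qquad T(g)=\log\|g/\gcd(g)\|_r .$$
Up to $O(1)$, the function $T(g)$ depends only on the projective point $[g_i]$, and it is unchanged if the entries are multiplied by nonzero constants. Since $|\gcd(g)|_r$ is bounded below,
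$$T(g)\le\log\|g\|_r+O(1). \tag{2.1}$$
In particular, $T(\hat g)\le T(g)+O(1)$ for every nonzero subtuple $\hat g$. If $[g_i]$ is nonconstant, then $T(g)\to\infty$ as $r\to\infty$.

## 3. Hypersurfaces containing a given variety

### 3.1. The blow-up

In this subsection the characteristic is arbitrary. Let $Z\subset\mathbb P^N$ satisfy (S), with $\mathcal I_Z(e-1)$ globally generated. Let $b_0,\dots,b_M$ be a basis of $V=H^0(\mathcal I_Z(e))$.

The blow-up $\pi:Y\to\mathbb P^N$ along $Z$ is the closure of the graph of $[b_0:\dots:b_M]$ in $\mathbb P^N_x\times\mathbb P^M_y$. Let $E$ be the exceptional divisor. The line bundle
$$L=\pi^*\mathcal O(e)(-E)=\mathcal O(0,1)|_Y$$
is globally generated. It is also ample: the forms of degree $e-1$ give a second embedding of $Y$ in a product of projective spaces, under which $L$ is the restriction of $\mathcal O(1,1)$.

For $a\in V$, let $\tilde a(y)$ be the linear form with $a=\tilde a(b_0,\dots,b_M)$. It defines a section of $L$.

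Put $q=N^2$ and fix $m\ge1$. Given $a_1,\dots,a_q\in V$ and linear forms $\ell_1,\dots,\ell_q$ in $x$, set
$$F=\sum_{i=1}^q a_i\ell_i^m,\qquad G_i(x,y)=\tilde a_i(y)\,\ell_i(x)^m .$$
All the terms of $F$ vanish on $Z$. The blow-up separates them, in the following sense.

**Lemma 3.1.** *For a general choice of the $a_i$ and $\ell_i$:*

(i) *the hypersurface $X=\{F=0\}$ is smooth;*

(ii) *for $k\in\{N,N+1\}$ and any pairwise disjoint nonempty sets $I_1,\dots,I_k\subset\{1,\dots,q\}$, the common zero locus in $Y$ of the $k$ forms $\sum_{i\in I_\nu}G_i$ is finite if $k=N$, and empty if $k=N+1$.*

*Proof.* Since $\mathbb P^N$ and $Y$ are proper, these are finitely many open conditions on an irreducible parameter space. It suffices to satisfy each one separately.

For (i) we use the dimension count of Kleiman and Altman [KA]. Fix forms $\ell_i$ without common zero, and let the $a_i$ vary.

If $x\notin Z$, choose $i$ and $b\in H^0(\mathcal I_Z(e-1))$ with $\ell_i(x)b(x)\ne0$. The forms $b\lambda\ell_i^m$, with $\lambda$ linear, realize every 1-jet at $x$. So being singular at $x$ imposes $N+1$ independent linear conditions on $(a_i)$.

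If $x\in Z_k$, the differentials $dF(x)$ fill the image of $\mathcal I_{Z,x}$ in $\mathfrak m_x/\mathfrak m_x^2$. So being singular at $x$ imposes $N-k>\dim Z_k$ conditions. Hence a general $F$ is nowhere singular.

For (ii), pick one index in each $I_\nu$ and set $a_i=0$ for all other indices. Both $L$ and $\pi^*\mathcal O(1)$ are globally generated by the forms in question. We can therefore choose the remaining pairs $(a_i,\ell_i)$ successively so that $G_i$ vanishes identically on no component of the preceding zero locus. Each step lowers the dimension by at least one, and $\dim Y=N$. ∎

### 3.2. Proof of Theorem B

Let $\operatorname{char}K=0$. Put $m=d-e$, so that $m>Nq(e+q)$, and choose $X$ as in Lemma 3.1. Suppose that $f=(f_0,\dots,f_N)$, with coprime entries, is an entire curve in $X$ not contained in $Z$.

The functions $b_j(f)$ are not all zero. Let $\delta$ be their greatest common divisor and put $\beta_j=b_j(f)/\delta$. Then $(f,\beta)$ is the lift of $f$ to $Y$. By monotonicity of the norms,
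$$-O(1)\le\log\|\beta\|_r\le e\,T(f)+O(1). \tag{3.1}$$
Put
$$\alpha_i=\tilde a_i(\beta),\qquad\lambda_i=\ell_i(f),\qquad g_i=\alpha_i\lambda_i^m=G_i(f,\beta).$$
Then $\sum_i g_i=F(f)/\delta=0$. For a set of indices $J$, write $g_J=(g_i)_{i\in J}$.

**Step 1: Runge's estimate on the blow-up.** *If $|J|=N+1$, then*
$$T(g_J)\ge m\,T(f)-O(1). \tag{3.2}$$

By Lemma 3.1(ii), the $G_i$ with $i\in J$ have no common zero on $Y$. So the entries of $g_J$ are coprime.

Embed $Y$ in a projective space by the monomials $y_jx^\mu$ with $|\mu|=m$. The $G_i$ become linear forms. By the Nullstellensatz, there is $k\ge1$ such that each coordinate $t$ satisfies an identity
$$t^k=\sum_{i\in J}P_{t,i}G_i$$
on $Y$, with $P_{t,i}$ homogeneous of degree $k-1$.

Evaluate these identities along $(f,\beta)$. The largest norm of a coordinate is $H_r=\|\beta\|_r\|f\|_r^m$. Hence $H_r^k\le cH_r^{k-1}\|g_J\|_r$ for a constant $c$. With (3.1), this gives (3.2).

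**Step 2: a Wronskian estimate.** Call a set of indices $\Sigma$ a *circuit* if the family $g_\Sigma$ is minimally linearly dependent over $K$. *If $\Sigma$ is a circuit with at least two elements, then*
$$T(g_\Sigma)\le q(e+q)\,T(f)+O(1). \tag{3.3}$$

In this step all indices lie in $\Sigma$, and all $g_i$ are nonzero. Let $W_i$ be the Wronskian of $(g_j)_{j\ne i}$. It is nonzero, because these functions are linearly independent and the characteristic is zero. The linear relation among the $g_j$ shows that $W_i=c_iW$ for a single function $W$ and constants $c_i\in K^*$.

Put $h_j=\alpha_j\lambda_j^q$, so that $g_j=h_j\lambda_j^{m-q}$. Every derivative of $g_j$ of order at most $q$ is divisible by $\lambda_j^{m-q}$. Therefore
$$R_i:=\frac{h_iW_i}{\prod_{j\ne i}\lambda_j^{m-q}}=c_i\,g_i\cdot\frac{W}{\prod_j\lambda_j^{m-q}}$$
is entire, and $[R_i]=[c_ig_i]$ as projective points.

Since $|W_i|_r\le\prod_{j\ne i}|g_j|_r$, we have $|R_i|_r\le\prod_j|h_j|_r$. By (3.1), $\log|h_j|_r\le(e+q)T(f)+O(1)$. Now (2.1) gives (3.3).

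**Step 3: splitting the equation.** Form a graph on $\{1,\dots,q\}$ by joining two indices when they lie in a common circuit. We claim that each connected component has at most $N$ vertices.

Otherwise the graph contains a tree with $N$ edges and a vertex set $J$ of size $N+1$. Choose a root $i_0$. For each edge, with parent $i$ and child $j$, write $g_j/g_i=s/t$ with $s,t$ entire and coprime.

Multiply the tuple $(g_i/g_{i_0})_{i\in J}$ by the product of all the denominators $t$. Each entry becomes a product with one factor, $s$ or $t$, for each edge. By (2.1) and (3.3),
$$T(g_J)\le\sum_{\text{edges }ij}T(g_i,g_j)+O(1)\le Nq(e+q)\,T(f)+O(1).$$
Since $m>Nq(e+q)$ and $T(f)\to\infty$, this contradicts (3.2). The claim follows.

As $q=N^2$, the graph has at least $N$ components. Every linear relation among the $g_i$ is a linear combination of relations supported on circuits, by induction on its support. Each circuit lies in a single component. Hence the relation $\sum g_i=0$ splits: $\sum_{i\in I}g_i=0$ for every component $I$.

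By Lemma 3.1(ii), the image of $(f,\beta)$ lies in a finite subset of $Y$. So $f$ is constant, a contradiction. ∎

### 3.3. Positive characteristic

In characteristic $p$ the Wronskians may vanish. For rational curves, the ampleness of $L$ gives a substitute. We use the theorem of Riedl and Woolf [RW, Theorem 1.2]: in positive characteristic, a very general hypersurface of degree $k\ge2N-1$ in $\mathbb P^N$ contains no rational curve. Such hypersurfaces exist over $K$ because $K$ is uncountable.

**Proposition 3.2.** *Let $\operatorname{char}K>0$, and let $Z$ and $e$ be as in §3.1. If $Z$ has no rational curve, then for every $k\ge 2N-1$ it lies in a smooth hypersurface of degree $ke$ with no rational curve.*

*Proof.* Choose $a_0,\dots,a_N\in V$ such that the $\tilde a_i$ have no common zero on $Y$. They define a morphism $\psi:Y\to\mathbb P^N$, which is finite and surjective because $L$ is ample. Let $\{\Phi=0\}$ be a hypersurface of degree $k$ with no rational curve, and put $F_0=\Phi(a_0,\dots,a_N)$.

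The hypersurface $\{F_0=0\}$ contains $Z$. A rational curve in it that is not contained in $Z$ would lift to $Y$, and $\psi$ would send the lift to a rational curve in $\{\Phi=0\}$. So $\{F_0=0\}$ has no rational curve.

By Lemma 3.1(i), there is a smooth hypersurface $\{F_1=0\}\supset Z$ of degree $ke$. Choose $t\in K$ transcendental over the field generated by the coefficients of $F_0$ and $F_1$. Then $X=\{F_0+tF_1=0\}$ contains $Z$ and is a geometric generic member of the pencil. It is smooth because one member is smooth. It has no rational curve, because in a projective family a rational curve specializes to a nonempty union of rational curves [Ko, II.2]. ∎

## 4. An entire curve on a Kummer threefold

Let $\mathbb F$ be the prime field of $K$. Call a plane quartic *generic* if its fifteen coefficients are algebraically independent over $\mathbb F$. Such a quartic is smooth.

**Proposition 4.1.** *If $A$ is the Jacobian of a generic plane quartic over an algebraically closed field, then $A/\pm1$ has no rational curve.*

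In characteristic zero this is Pirola's theorem [Pi] that the Kummer variety of a very general principally polarized abelian threefold has no rational curve. Positive characteristic is treated by Oort and de Jong [OdJ]. For completeness, §6 gives a proof valid in every characteristic.

The open unit ball of $K$ is uncountable. So we can choose a quartic form $Q$ whose coefficients are algebraically independent over $\mathbb F$ and have absolute value less than $1$. Let $A$ be the Jacobian of the generic quartic
$$x_0x_1x_2(x_0+x_1+x_2)+Q(x_0,x_1,x_2)=0. \tag{4.1}$$

This curve reduces to four lines in general position. It is therefore a Mumford curve, and its Jacobian has a uniformization
$$A^{\mathrm{an}}=(\mathbb G_m^{\mathrm{an}})^3/\Lambda,\qquad\Lambda\cong\mathbb Z^3$$
(see (U2) in §6). Let $\kappa:A\to Z=A/\pm1$ be the quotient map.

**Proposition 4.2.** *The threefold $Z$ has a Zariski dense entire curve.*

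*Proof.* Let $\theta:\mathbb G_m^{\mathrm{an}}\to A^{\mathrm{an}}$ be the homomorphism $w\mapsto(w,1,1)\bmod\Lambda$. Since $\Lambda$ is countable, the subgroup $\theta(K^*)$ is infinite.

The threefold $A$ is simple. Otherwise it would contain an elliptic curve through the origin, whose image in $Z$ would be rational, contrary to Proposition 4.1. Hence $\theta(K^*)$ is Zariski dense in $A$.

Embed $Z$ in a projective space and write $\kappa\circ\theta=[U_0:\dots:U_s]$, where the $U_j$ are Laurent series convergent on $\mathbb G_m$ and $U_0\ne0$. Since $\theta(w^{-1})=-\theta(w)$, the map $\kappa\circ\theta$ is invariant under $w\mapsto w^{-1}$. Thus
$$U_j(w)U_0(w^{-1})=U_j(w^{-1})U_0(w).$$
This says that $U_j(w)U_0(w^{-1})$ is invariant under $w\mapsto w^{-1}$. So it has the form
$$c_{j,0}+\sum_{n\ge1}c_{j,n}(w^n+w^{-n}),\qquad |c_{j,n}|r^n\to0\ \text{ for every } r.$$

Write $w^n+w^{-n}=P_n(w+w^{-1})$, with $P_n\in\mathbb Z[z]$ of degree $n$. Then $|P_n|_r\le r^n$ for $r\ge1$. Hence
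$$f_j(z)=c_{j,0}+\sum_{n\ge1}c_{j,n}P_n(z)$$
is entire. After division by their greatest common divisor, the $f_j$ define an analytic map $f$ on $\mathbb A^1$ with
$$f(w+w^{-1})=\kappa(\theta(w)).$$
Its image lies in $Z$ and is Zariski dense there. ∎

## 5. Proofs of Theorems A and C

**Proof of Theorem A.** Take $Z$ from §4. It is smooth outside the finite set $\kappa(A[2])$. If $\operatorname{char}K\neq2$, the completed local ring at each singular point is $K[[t_1,t_2,t_3]]^{\pm1}$, which has embedding dimension $6$. If $\operatorname{char}K=2$, take $n\ge 6$ at least as large as every embedding dimension of $Z$. Put $N=n+1$.

In any projective embedding, the secant variety of $Z$ has dimension at most $7\le N$. The union of the embedded Zariski tangent spaces has dimension at most $n$. Successive projections from general points therefore embed $Z$ in $\mathbb P^N$.

Condition (S) holds. On the smooth locus it reads $3<N-3$. At the finitely many singular points it says that the embedding dimension is less than $N$.

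In characteristic zero, apply Theorem B. A rational curve in the resulting hypersurface $X$ restricts to an entire curve, so it lies in $Z$. This is impossible by Proposition 4.1. In positive characteristic, apply Proposition 3.2.

In both cases $X$ is smooth and has no rational curve. Its degree exceeds $N+1$, so its canonical bundle is ample. It contains the entire curve of Proposition 4.2. ∎

**Proof of Theorem C.** Let $k\subset K$ be the given subfield. The coefficients of the equation of $X$ generate a finitely generated field, which embeds in $k$. Since $K$ is algebraically closed of infinite transcendence degree, this embedding extends to an automorphism $\sigma$ of $K$.

Then $X^\sigma=X'\times_kK$ for a hypersurface $X'$ over $k$. The existence of a rational curve is invariant under field isomorphisms and under extensions of algebraically closed fields. So $X'$ has no rational curve over the residue field $\widetilde K\supset k$.

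We finish with the usual reduction argument (compare [Ch94, JV]). Let $f:\mathbb A^{1,\mathrm{an}}\to(X^\sigma)^{\mathrm{an}}$ be a map of Berkovich spaces [Be]. For each $\xi\in\mathbb A^{1,\mathrm{an}}$, the residue field of the valued field $\mathscr H(\xi)$ is either $\widetilde K$ or a rational function field $\widetilde K(z)$. If $f(\xi)$ reduced to a nonclosed point of $X'_{\widetilde K}$, we would get a nonconstant $\widetilde K(z)$-point of $X'$, that is, a rational curve.

So every $f(\xi)$ reduces to a closed point. The preimages of closed points under reduction are disjoint open sets, and $\mathbb A^{1,\mathrm{an}}$ is connected. Hence the image of $f$ lies in a single residue class of projective space, which is an open unit polydisc. The affine coordinates of $f$ are then bounded entire functions, so $f$ is constant. ∎

## 6. Proof of Proposition 4.1 in every characteristic

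The argument is a tropical version of Pirola's rigidity and specialization argument. Let $K'$ be a complete, algebraically closed, nontrivially valued field with valuation $\operatorname{val}$. Let $C$ be a smooth projective curve of positive genus over $K'$. We use two standard facts.

**(U1)** The space $C^{\mathrm{an}}$ deformation retracts onto its minimal skeleton $\Gamma$. This is a finite metric graph on which automorphisms of $C$ act isometrically. Let $g$ be an invertible analytic function on the universal topological cover of $C^{\mathrm{an}}$. On the preimage of $\Gamma$, the function $\operatorname{val}g$ is piecewise affine with integer slopes, and its outgoing slopes at each point sum to zero [Be, BPR, Th].

**(U2)** The group $H_1(\Gamma,\mathbb Z)$ is functorially the character group of the torus in the uniformization of $\operatorname{Jac}C$. If $C$ has a semistable reduction with only rational components, then $(\operatorname{Jac}C)^{\mathrm{an}}=(\mathbb G_m^{\mathrm{an}})^h/\Lambda$, where $h$ is the genus. In that case $\operatorname{val}$ maps $\Lambda$ isomorphically onto $\Omega\mathbb Z^h$, where $\Omega$ is the Gram matrix of the edge-length pairing on $H_1(\Gamma,\mathbb Z)$ [BR].

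**Lemma 6.1.** *Let $A$ be an abelian threefold over $K'$ with $A^{\mathrm{an}}=(\mathbb G_m^{\mathrm{an}})^3/\Lambda$ and $\operatorname{val}\Lambda=\Omega\mathbb Z^3$. Suppose that $\Omega$ is symmetric and that its six entries $\Omega_{ij}$, $i\le j$, are linearly independent over $\mathbb Q$. Then $A/\pm1$ has no rational curve.*

*Proof.* Suppose that $R\subset A/\pm1$ is the image of a rational curve. Let $D\subset A$ be an integral curve over $R$, with normalization $\varphi:C\to D$.

A generically injective map of curves is purely inseparable on function fields, so it preserves the geometric genus. Since $A$ has no rational curve, it follows that $-D=D$. So $C$ has a nontrivial involution $\iota$ with $\varphi\iota=-\varphi$, and for the same reason $C/\iota\cong\mathbb P^1$. Thus $\iota$ acts as $-1$ on $\operatorname{Jac}C$, and hence on $H_1(\Gamma,\mathbb Z)$.

The map $\varphi$ lifts to a map from the universal cover of $C^{\mathrm{an}}$ to $(\mathbb G_m^{\mathrm{an}})^3$, with a monodromy homomorphism $H_1(\Gamma,\mathbb Z)\to\Lambda$. We will show that the monodromy is trivial. Then the lift is defined on the proper curve $C^{\mathrm{an}}$ and is constant, a contradiction.

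Taking valuations gives a piecewise affine map $\Gamma\to\mathbb R^3/\Omega\mathbb Z^3$. Subdivide $\Gamma$ so that this map is affine on edges and $\iota$ permutes the vertices. For each vertex $v$, choose $x_v\in\mathbb R^3$ representing its image. For an oriented edge $\epsilon$ from $v$ to $v'$, let $l_\epsilon$ be its length and $w_\epsilon\in\mathbb Z^3$ the slope along it. There are vectors $n_\epsilon,n_v\in\mathbb Z^3$ such that
$$x_{v'}-x_v=l_\epsilon w_\epsilon+\Omega n_\epsilon,\qquad x_{\iota v}=-x_v+\Omega n_v. \tag{6.1}$$
Also $w_{\iota\epsilon}=-w_\epsilon$, and by (U1) the slopes of the edges leaving any vertex sum to zero. We must show that $\sum_{\epsilon\in\gamma}n_\epsilon=0$ for every closed edge path $\gamma$.

Let $u=(u_1,u_2,u_3)$ be indeterminates. By hypothesis there is a $\mathbb Q$-linear map $\rho:\mathbb R\to\mathbb Q(u)$ with $\rho(\Omega_{ij})=u_iu_j$. Applied coordinatewise, it gives $\rho(\Omega n)=(u\cdot n)u$ for $n\in\mathbb Z^3$. Put $y_v=u\times\rho(x_v)$. Then (6.1) gives
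$$y_{v'}-y_v=\rho(l_\epsilon)\,u\times w_\epsilon,\qquad y_{\iota v}=-y_v. \tag{6.2}$$

Set $c_\epsilon=y_v\cdot w_\epsilon=y_{v'}\cdot w_\epsilon$. This changes sign when $\epsilon$ is reversed, and it sums to zero over the edges leaving any vertex. So $c$ is a cycle in $H_1(\Gamma,\mathbb Q(u))$. It satisfies $c_{\iota\epsilon}=c_\epsilon$, whereas $\iota$ acts as $-1$ on this group. Hence $c=0$. Thus each $y_v$ is orthogonal to $u$ and to the slope of every edge at $v$.

Now fix a closed path $\gamma$. Discard the edges of slope zero, along which $y$ is constant. Divide the remaining cyclic sequence of edges into maximal runs with parallel slopes.

Between two consecutive runs, with directions $w$ and $w'$, the vector $y$ is orthogonal to $u,w,w'$. These form a basis of $\mathbb Q(u)^3$, so $y=0$ there. Thus $y$ takes the same value at the two ends of each run. This also holds if there is only one run, because $\gamma$ is closed.

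By (6.2), the sum $\sum\rho(l_\epsilon)w_\epsilon$ over a run has zero cross product with $u$. It is a multiple of the direction $w$ of the run, and $u\times w\ne0$, so it vanishes. Finally, sum the first equation of (6.1) over $\gamma$ and apply $\rho$. We get $(u\cdot\sum n_\epsilon)\,u=0$, so $\sum n_\epsilon=0$. ∎

**Proof of Proposition 4.1.** All generic quartics in a given characteristic are base changes of one curve over the algebraic closure of $\mathbb F(c_1,\dots,c_{15})$. So it suffices to treat one of them. We use a curve (4.1) over the Hahn series field $K'=\overline{\mathbb F}((t^{\mathbb R}))$.

Evaluation at the six nodes of the four lines, with coordinates in $\mathbb F$, gives six linear forms on the space of quartics. They are independent: the squared product of the two lines missing a given node vanishes at exactly the other five nodes. Complete them to fifteen linear coordinates over $\mathbb F$.

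Let $Q$ have coordinates $t^{\tau_1},\dots,t^{\tau_{15}}$, where the $\tau_i\in(1,2)$ are linearly independent over $\mathbb Q$. These elements are algebraically independent, so (4.1) is generic.

Its skeleton is the complete graph on four vertices. The length of the edge belonging to a node $P$ is the valuation of the critical value of the affine equation near $P$. By Hensel's lemma, the critical point differs from $P$ by terms of valuation greater than $1$. So the critical value is $Q(P)$ plus terms of valuation greater than $2$. The six edge lengths are therefore $\tau_1,\dots,\tau_6$.

As a basis of $H_1$, take the three triangles through one vertex. The off-diagonal entries of $\Omega$ are, up to sign, the lengths of the three edges at that vertex. The diagonal entries are the perimeters of the triangles. These six numbers are linearly independent over $\mathbb Q$, so Lemma 6.1 applies. ∎
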